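\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=red]{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Sph}{{\mathbb S}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\wt}[1]{{\widetilde{#1}}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\wind}{\operatorname{wind}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[A three-phase problem on the sphere]{On Bishop's three-phase problem on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the characteristic constants of three disjoint open subsets of a sphere of any dimension add up to at least $9/2$, with equality only for three equal lunes. This settles Bishop's conjecture on the $Y$-partition and gives the sharp three-phase Alt-Caffarelli-Friedman formula. The optimality of the $Y$-partition was previously known with the maximum in place of the sum.
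\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $D_1,D_2,D_3$ be disjoint nonempty open subsets of the unit sphere $\Sph^n\subset\R^{n+1}$. Write $\lambda(D_i)$ for the first Dirichlet eigenvalue of $D_i$, and define the characteristic constant $\alpha(D_i)>0$ by $\alpha(\alpha+n-1)=\lambda$. In his 1992 list of questions on harmonic measure, Bishop \cite{Bi} conjectured that the best way to divide $\Sph^2$ into three parts is the \emph{$Y$-partition}, made of three lunes of angle $2\pi/3$. In the form stated in \cite{HHT2}, the conjecture says that this partition minimizes $\lambda(D_1)+\lambda(D_2)+\lambda(D_3)$. We prove it in every dimension, and in the stronger form which involves the characteristic constants.

\begin{theorem}\label{t:main}
Let $n\geq2$ and let $D_1,D_2,D_3\subset\Sph^n$ be disjoint nonempty open sets. Then
\[
\sum_{i=1}^3\alpha(D_i)\geq\frac92
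\qquad\text{and}\qquad
\sum_{i=1}^3\lambda(D_i)\geq\frac92\Bigl(n+\frac12\Bigr).
\]
Equality holds for the $Y$-partition. Conversely, equality in either estimate implies that the $D_i$ form the $Y$-partition, up to an isometry and sets of measure zero.
\end{theorem}

We deduce this from an inequality for the standard Gaussian measure $\gamma$ on $\R^d$. By the \emph{$Y$-triple} we mean the restrictions of $|\mathrm{Re}\,(x_1+ix_2)^{3/2}|$ to the three wedges where this function is positive, each extended by zero.

\begin{theorem}\label{t:gauss}
Let $d\geq2$ and let $u_1,u_2,u_3\in W^{1,2}(\R^d,\gamma)$ be nonnegative and nonzero, with $u_iu_j=0$ for $i\neq j$. Then
\[
\sum_{i=1}^3\frac{\int|\nabla u_i|^2\,d\gamma}{\int u_i^2\,d\gamma}\geq\frac92 .
\]
Equality holds if and only if, after an orthogonal change of variables, the $u_i$ are multiples of the members of the $Y$-triple.
\end{theorem}

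The corresponding result for two sets is the Friedland-Hayman inequality $\alpha(D_1)+\alpha(D_2)\geq2$ of \cite{FH}. It underlies the monotonicity formula of Alt, Caffarelli and Friedman \cite{ACF}, and through it the bound for a product of two harmonic measures used in two-phase problems such as \cite{AMTV}. For three phases we obtain the following.

\begin{corollary}\label{c:acf}
Let $n\geq2$ and $B(\xi,R)\subset\R^{n+1}$.
\begin{itemize}
\item[(a)] If $u_1,u_2,u_3\in W^{1,2}(B(\xi,R))$ are nonnegative and subharmonic, and $u_iu_j=0$ a.e.\ for $i\ne j$, then
\[
r\mapsto\prod_{i=1}^3\frac1{r^3}\int_{B(\xi,r)}\frac{|\nabla u_i(y)|^2}{|y-\xi|^{n-1}}\,dy
\]
is finite and nondecreasing on $(0,R)$.
\item[(b)] If $\omega_1,\omega_2,\omega_3$ are the harmonic measures of three disjoint domains in $\R^{n+1}$, with poles outside $B(\xi,R)$, then
\[
\prod_{i=1}^3\omega_i(B(\xi,r))\leq C_n\Bigl(\frac rR\Bigr)^{3n+3/2}\qquad\text{for }0<r<R.
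\]
\end{itemize}
\end{corollary}

Three wedges of angle $2\pi/3$ show that both exponents are sharp.

The closest earlier results concern the maximum instead of the sum. Helffer, Hoffmann-Ostenhof and Terracini \cite{HHT2} proved that $\max_i\alpha(D_i)\geq3/2$ on $\Sph^2$, and Soave and Terracini \cite{ST} extended this to all dimensions. These theorems follow from Theorem \ref{t:main}, but a monotonicity formula requires the sum. Conti, Terracini and Verzini \cite{CTV2} proved such a formula with an exponent defined by the optimal partition problem, whose value was left undetermined. Symmetrization, as in \cite{FH}, gives a lower bound for the sum which cannot be sharp, because three caps do not tile the sphere. Numerical evidence for the conjecture appears in \cite{ER}. To our knowledge, Theorem \ref{t:main} was open for every $n\geq2$.

The proof draws on three ideas from earlier work.
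\begin{itemize}
\item The first also appears in the blowup argument of Azzam, Mourgoglou, Tolsa and Volberg \cite{AMTV}, and of Tolsa and Volberg \cite{TV}. If two disjointly supported phases are normalized so that their boundary measures agree, then their difference solves the equation across the boundary, and this structure survives strong $L^2$ limits. Here Lagrange multipliers provide the normalization. For optimal partitions the matching conditions are due to \cite{CTV1,CTV2}, and with three phases the signed function lives on a double cover, as in \cite{HHT1,HHT2}.
\item The second is the passage to Gauss space, used for two phases by Beckner, Kenig and Pipher (see \cite[Chapter 12]{CS}). There we reduce the dimension by means of translations, as was done for Gaussian isoperimetric problems by McGonagle and Ross \cite{MR} and by Milman and Neeman \cite{MN}.
\item The third is the observation of Helffer, M.\ and T.\ Hoffmann-Ostenhof and Owen \cite{HHOO} that the nodal set of an odd ground state on a double cover does not separate the base.
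\end{itemize}

The main new step is an \emph{upper} bound: for a triple which minimizes an arbitrary smooth increasing function of the three Rayleigh quotients, the mean of the quotients, weighted by the multipliers, is at most $3/2$ (Lemma \ref{l:main}). The constant comes from the planar isoperimetric inequality, applied to the level curves of a stream function built from the first derivatives of the signed function. Geometrically, the bound says that the set of attainable quotients is star-shaped about $(\frac32,\frac32,\frac32)$, and so it should lie above its tangent plane at that point. Section \ref{s:compact} turns this picture into a proof.

\section{Gaussian preliminaries}

We write $\rho$ for the density of $\gamma$, $\|\cdot\|$ for the norm of $L^2(\gamma)$, and
\[
L=\Delta-x\cdot\nabla,\qquad R(f)=\|\nabla f\|^2/\|f\|^2 .
\]
A triple $u=(u_1,u_2,u_3)$ as in Theorem \ref{t:gauss} is called \emph{admissible}, and we put $R(u)=(R(u_1),R(u_2),R(u_3))$.

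Let $e$ be a unit vector and $x_e=x\cdot e$. If $f\in W^{1,2}(\gamma)$ and $\phi=f\sqrt\rho$, an integration by parts gives
\begin{equation}\label{e:osc}
\|\partial_ef\|^2=\int\Bigl((\partial_e\phi)^2+\frac{x_e^2}4\phi^2-\frac12\phi^2\Bigr)dx .
\end{equation}
Hence
\begin{equation}\label{e:moment}
\bigl\||x|f\bigr\|^2\leq4\|\nabla f\|^2+2d\|f\|^2 .
\end{equation}
Together with Rellich's theorem, this shows that $W^{1,2}(\gamma)$ embeds compactly in $L^2(\gamma)$. The conditions $u_iu_j=0$ pass to strong limits, so we have:

\begin{lemma}\label{l:exist}
Let $u^k$ be admissible triples with $\|u_i^k\|=1$ and $R(u^k)\to\lambda\in\R^3$. Then a subsequence converges, strongly in $L^2(\gamma)$ and weakly in $W^{1,2}(\gamma)$, to an admissible triple $u$ with $R(u_i)\leq\lambda_i$. Consequently $\Phi(R(u))$ attains its minimum over admissible triples whenever $\Phi:\R^3\to\R$ is continuous, nondecreasing in each variable, and satisfies $\Phi(\lambda)\geq\frac13\sum_i\lambda_i$.
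\end{lemma}

We use two known results in the plane. The first is due to Hartman and Wintner \cite{HW}; see also \cite[Section 2]{HHT1}.

\begin{theorem}\label{t:HW}
Let $W\not\equiv0$ be a real weak solution of $\Delta W=bW$ in a planar domain, with $b\in L^\infty_{loc}$. At each zero $\zeta_0$ of $W$ there are an integer $k\geq1$ and a complex number $a\neq0$ such that
\[
W(\zeta)=\mathrm{Re}\,\bigl(a(\zeta-\zeta_0)^k\bigr)+o(|\zeta-\zeta_0|^k),
\]
and this expansion may be differentiated once. In particular, the zero set has zero area, and it divides a small disc centered at $\zeta_0$ into $2k$ sectors, each containing a segment which ends at $\zeta_0$.
\end{theorem}

The second describes segregated configurations. The Lipschitz bound is from \cite{CTV1} and the rest is from \cite[Theorem 1.1 and Section 8]{TT}.

\begin{theorem}\label{t:TT}
Let $u$ be an admissible triple in $\R^2$ and let $\lambda_1,\lambda_2,\lambda_3\geq0$. Suppose that the distributions $\mu_i=(L+\lambda_i)u_i$ satisfy
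\begin{equation}\label{e:S}
0\leq\mu_i\leq\mu_j+\mu_k\qquad\text{whenever }\{i,j,k\}=\{1,2,3\}.
\end{equation}
Then $u$ is locally Lipschitz. Moreover, the set $N=\{u_1=u_2=u_3=0\}$ has a subset $\Sigma$, locally finite in $\R^2$, such that near each point of $N\setminus\Sigma$ the set $N$ is a $C^1$ curve and $|\nabla u|$ has a nonzero limit on it from either side. In particular, $N$ has zero area.
\end{theorem}

These references treat the Laplacian with right-hand sides $f_i(x,s)$. To apply them, and to apply Theorem \ref{t:HW} to $L$, multiply by $\sqrt\rho$. In the plane this turns $L+\lambda_i$ into $\Delta+\lambda_i+1-|x|^2/4$.

Next we reduce the problem on the sphere to the Gaussian one.

\begin{lemma}\label{l:sphere}
Let $f\in W^{1,2}(\Sph^n)$ have Rayleigh quotient $\alpha(\alpha+n-1)$, with $\alpha>0$. Then $u(x)=|x|^\alpha f(x/|x|)$ belongs to $W^{1,2}(\R^{n+1},\gamma)$ and $R(u)=\alpha$. Thus Theorem \ref{t:gauss} implies Theorem \ref{t:main}.
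\end{lemma}

\begin{proof}
In polar coordinates,
\[
R(u)=\alpha(2\alpha+n-1)\,\frac{\int_0^\infty r^{2\alpha+n-2}e^{-r^2/2}\,dr}{\int_0^\infty r^{2\alpha+n}e^{-r^2/2}\,dr}=\alpha .
\]
Applying this to nonnegative first eigenfunctions of the $D_i$, we obtain the first inequality of Theorem \ref{t:main} and its equality case. The second follows because $\alpha(\alpha+n-1)$ is convex and strictly increasing for $\alpha>0$.
\end{proof}

\begin{remark}
Adding variables on which $u$ does not depend leaves $R(u)$ unchanged. So in the proof of Theorem \ref{t:gauss} we fix $d\geq3$. The spare variable will be needed in Lemma \ref{l:stable}.
\end{remark}

\section{Optimal triples}

\begin{definition}
Let $u$ be admissible in $\R^d$, and put $\lambda_i=R(u_i)$ and $w_i=\|u_i\|^2$. We call $u$ \emph{optimal} if $\sum_iw_i=1$ and there is a function $\Phi:\R^3\to\R$, of class $C^2$ near $\lambda$, such that
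\[
\nabla\Phi(\lambda)=w\qquad\text{and}\qquad\Phi(R(v))\geq\Phi(\lambda)\quad\text{for all admissible }v .
\]
The numbers $w_i$ are the \emph{weights} of $u$.
\end{definition}

If $u$ minimizes $\Phi\circ R$, with $\Phi$ of class $C^2$ near $R(u)$, and the partial derivatives of $\Phi$ at $R(u)$ are positive with sum $1$, then $u$ becomes optimal once each $u_i$ is multiplied by a suitable constant. This section and the next two are devoted to the following result.

\begin{lemma}[Main Lemma]\label{l:main}
Let $u$ be optimal. After a rotation, $u$ depends only on $x_1,x_2$ and satisfies \eqref{e:S}. Moreover,
\begin{equation}\label{e:homog}
\sum_i\|x\cdot\nabla u_i-\lambda_iu_i\|^2\leq\sum_iw_i(\lambda_i-c)^2\qquad\text{for all }c\in\R,
\end{equation}
and
\begin{equation}\label{e:star}
\sum_iw_i\lambda_i\leq\frac32,
\end{equation}
with equality in \eqref{e:star} only if $\lambda_1=\lambda_2=\lambda_3=3/2$.
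\end{lemma}

Fix an optimal triple $u$. We compare it with other triples by means of the next lemma.

\begin{lemma}\label{l:compare}
For small $t>0$ let $v^t$ be admissible, with $\|v_i^t\|^2=w_i+O(t)$, and set
\[
E_i(t)=\|\nabla v_i^t\|^2-\lambda_i\|v_i^t\|^2 .
\]
If every $E_i(t)$ is $O(t)$, then $\sum_iE_i(t)\geq-Ct^2$. If every $E_i(t)$ is $o(t)$, then $\sum_iE_i(t)\geq-o(t^2)$.
\end{lemma}

\begin{proof}
We have $w_i(R(v_i^t)-\lambda_i)=E_i(t)(1+O(t))$. So Taylor's formula gives
\[
0\leq\Phi(R(v^t))-\Phi(\lambda)=\sum_iE_i(t)+O\bigl(t|E(t)|+|E(t)|^2\bigr).\qedhere
\]
\end{proof}

\begin{lemma}\label{l:first}
If $\psi\in W^{1,2}(\gamma)$ and $|\psi|\leq Cu_i$, then
\begin{equation}\label{e:EL}
\int\nabla u_i\cdot\nabla\psi\,d\gamma=\lambda_i\int u_i\psi\,d\gamma .
\end{equation}
Also, $e^{|x|}(u_i+|\nabla u_i|)\in L^2(\gamma)$.
\end{lemma}

\begin{proof}
Replacing $u_i$ by $u_i\pm t\psi$ keeps the triple admissible for small $t$, so Lemma \ref{l:compare} gives \eqref{e:EL}. Now take $\psi=\eta^2u_i$ with $\eta=e^{\min(|x|,M)}$. Then
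\[
\|\nabla(\eta u_i)\|^2=\lambda_i\|\eta u_i\|^2+\|u_i\nabla\eta\|^2\leq(\lambda_i+1)\|\eta u_i\|^2 .
\]
By \eqref{e:moment}, $\int(|x|^2-C)\eta^2u_i^2\,d\gamma\leq0$ with $C$ independent of $M$. Thus $\|\eta u_i\|$, and then $\|\nabla(\eta u_i)\|$, stay bounded as $M\to\infty$.
\end{proof}

\begin{lemma}\label{l:plane}
After a rotation, $u$ depends only on $x_1$ and $x_2$.
\end{lemma}

\begin{proof}
Let $e$ be a unit vector and $\phi_i=u_i\sqrt\rho$. First replace $x_e$ by $sx_e$ in each $\phi_i$, where $s=1\pm t$, and multiply by $\sqrt s$ to preserve the $L^2$ norm. By \eqref{e:osc}, the resulting triple has
\[
E_i=(s^2-1)\int(\partial_e\phi_i)^2\,dx+(s^{-2}-1)\int\frac{x_e^2}4\phi_i^2\,dx .
\]
By Lemma \ref{l:compare}, the two integrals have the same sum over $i$. Using \eqref{e:osc} again,
\begin{equation}\label{e:virial}
\sum_i\|\partial_eu_i\|^2=\frac12\sum_i\int(x_e^2-1)u_i^2\,d\gamma .
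\end{equation}

Next take $v^t=u(\cdot+te)$, and put $\eta_t=\exp(tx_e-t^2/2)$ and $m_i=\int xu_i^2\,d\gamma$. Then $\|v_i^t\|^2=\int u_i^2\eta_t\,d\gamma=w_i+O(t)$. By truncation and the integrability in Lemma \ref{l:first}, we may use $\psi=u_i\eta_t$ in \eqref{e:EL}. This yields
\begin{align*}
E_i(t)&=\int(|\nabla u_i|^2-\lambda_iu_i^2)\eta_t\,d\gamma
=-\int u_i\nabla u_i\cdot\nabla\eta_t\,d\gamma\\
&=-\frac t2\int(x_e-t)u_i^2\eta_t\,d\gamma
=-\frac t2\,m_i\cdot e-\frac{t^2}2\int(x_e^2-1)u_i^2\,d\gamma+O(t^3).
\end{align*}
Since $e$ is arbitrary, the first part of Lemma \ref{l:compare} gives $m_1+m_2+m_3=0$. So the $m_i$ lie in a two-dimensional subspace. If $e$ is orthogonal to it, then $E_i(t)=O(t^2)$ and, by \eqref{e:virial},
\[
\sum_iE_i(t)=-t^2\sum_i\|\partial_eu_i\|^2+O(t^3).
\]
The second part of Lemma \ref{l:compare} forces $\partial_eu=0$.
\end{proof}

From now on we regard $u$ as a function on $\R^2$, and we set $\Omega_i=\{u_i>0\}$.

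\begin{lemma}\label{l:measures}
The triple $u$ satisfies \eqref{e:S}, and each $\Omega_i$ is open and connected.
\end{lemma}

\begin{proof}
Let $0\leq\eta\in C_c^\infty(\R^2)$. Take $\psi=\eta\min(u_i/\varepsilon,1)$ in \eqref{e:EL}, discard the nonnegative term containing $|\nabla u_i|^2$, and let $\varepsilon\to0$. This shows that $\mu_i\geq0$. Taking $\psi=\min(u_i,\varepsilon)$ instead, we get
\begin{equation}\label{e:strip}
\int_{\{u_i\leq\varepsilon\}}|\nabla u_i|^2\,d\gamma\leq C\varepsilon .
\end{equation}
Put $\hat u=u_1-u_2-u_3$ and consider the admissible triple
\[
v_1^t=(\hat u+t\eta)^+,\qquad v_2^t=(u_2-t\eta)^+,\qquad v_3^t=(u_3-t\eta)^+ .
\]
We have $\|v_i^t\|^2=w_i\pm2t\int u_i\eta\,d\gamma+O(t^2)$, with the plus sign only for $i=1$, and $\sum_i\|\nabla v_i^t\|^2=\|\nabla(\hat u+t\eta)\|^2$. Therefore
\[
\sum_iE_i(t)=2t\int\eta\rho\,d(\mu_2+\mu_3-\mu_1)+O(t^2).
\]
By \eqref{e:strip}, $E_2(t)$ and $E_3(t)$ are $O(t)$, and hence so is $E_1(t)$. Lemma \ref{l:compare} now gives $\mu_1\leq\mu_2+\mu_3$, and \eqref{e:S} follows by symmetry.

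By Theorem \ref{t:TT}, $u$ is locally Lipschitz, so $\Omega_i$ is open. Let $\Omega'$ be a component of $\Omega_i$. By \eqref{e:EL} with $\psi=u_i\chi_{\Omega'}$, we have $R(u_i\chi_{\Omega'})=\lambda_i$. Replacing $u_i$ by a multiple of $u_i\chi_{\Omega'}$ thus gives another optimal triple, to which Theorem \ref{t:TT} also applies. It vanishes on the open set $\Omega_i\setminus\Omega'$, which must then be empty.
\end{proof}

\section{Gluing the three phases}

Let $N$ and $\Sigma$ be given by Theorem \ref{t:TT}, and set
\[
X=\R^2\setminus\Sigma,\qquad V=\sum_i\lambda_i\chi_{\Omega_i}.
\]
Near a point of $N\setminus\Sigma$, the two sides of $N$ lie in phases $\Omega_i$ and $\Omega_j$. If $i=j$, then $\mu_i=0$ there by \eqref{e:S}, contrary to the strong maximum principle. So $i\neq j$, and \eqref{e:S} gives $\mu_i=\mu_j$ there. Hence $U=u_i-u_j$ solves
\begin{equation}\label{e:U}
(L+V)U=0
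\end{equation}
across $N$, with $\nabla U\neq0$ on $N$. Near a point of $\Omega_i$ the same equation holds for $U=u_i$. As $VU$ is locally Lipschitz, $U\in W^{3,p}_{loc}$ for all $p<\infty$, and in particular $U\in C^2$.

Thus each point of $X$ carries exactly two germs $\pm U$ of $C^1$ functions with modulus $u_1+u_2+u_3$. These germs form a double cover $\wt X\to X$, possibly disconnected, on which $U$ is a well-defined function. A function on $\wt X$ is \emph{odd} if it changes sign when the sheets are exchanged, as $U$ and its derivatives do. The product of two odd functions is a function on $X$, and all integrals below are taken over $X$. Since $N$ has zero area, we may differentiate \eqref{e:U} in each phase to obtain, for $e\in\R^2$,
\begin{equation}\label{e:derived}
(L+V-1)\,\partial_eU=0,\qquad(L+V)(x\cdot\nabla U)=2\Delta U .
\end{equation}
These identities hold a.e., and hence weakly on $\wt X$, because $\nabla U\in W^{2,p}_{loc}$.

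We call $p\in\Sigma$ a \emph{branch point} if a small circle around $p$ does not lift to a closed loop in $\wt X$.

\begin{lemma}\label{l:branch}
There are at most two branch points, and $|\nabla U|\,|\nabla^2U|$ is locally bounded in $\R^2$.
\end{lemma}

\begin{proof}
Let $p\in\Sigma$. In complex notation, $W(\zeta)=(U\sqrt\rho)(p+\zeta^2)$ is single valued and Lipschitz near $0$, with $|W|\leq C|\zeta|^2$. It solves $\Delta W=bW$, with $b$ bounded, in a punctured disc and so in the whole disc. By Theorem \ref{t:HW}, $p$ is accessible by an arc from every $\Omega_i$ whose closure contains it.

If $p$ is a branch point, it lies in the closure of all three phases, since otherwise some $u_i-u_j$ would be a single-valued branch of $U$ around $p$. The phases are disjoint and connected. So three branch points would produce an embedding of the graph $K_{3,3}$ in the plane, which is impossible.

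At a branch point $W(-\zeta)=-W(\zeta)$. The order $k$ in Theorem \ref{t:HW} is then odd, and so at least $3$. With $r=|x-p|$ we get $|U|\leq Cr^{3/2}$, and interior estimates on discs of radius $r/2$ give $|\nabla U|\leq Cr^{1/2}$ and $|\nabla^2U|\leq Cr^{-1/2}$. Near any other point of $\Sigma$, a branch of $U$ is single valued and Lipschitz, so it solves \eqref{e:U} across that point and is $C^2$ there.
\end{proof}

For odd functions $f,h$, one of them with compact support in $\wt X$, put
\[
Q(f,h)=\int\bigl(\nabla f\cdot\nabla h-(V-1)fh\bigr)\,d\gamma .
\]
The next lemma shows that the derivatives $\partial_eU$ are ground states among odd functions.

\begin{lemma}\label{l:stable}
If $f$ is odd, locally Lipschitz and compactly supported in $\wt X$, then $Q(f,f)\geq0$.
\end{lemma}

\begin{proof}
By approximation we may assume that $f$ is smooth. Cover the projection of its support by finitely many small closed discs in $X$. We choose them so that each one either lies in some $\Omega_i$, or has a neighborhood where $u_i-u_j$ is a branch of $U$ with nonvanishing gradient. For small $|s|$ define a triple $u^s$ as follows. On a disc of the first kind take the branch $U=u_i$ and put $u_i^s=U+sf$. On a disc of the second kind take $U=u_i-u_j$ and put $u_i^s=(U+sf)^+$ and $u_j^s=(U+sf)^-$. The other components vanish on these discs, and $u^s=u$ outside them. For small $|s|$ the definitions agree on overlaps, and $u^s$ is admissible. By the implicit function theorem, $\|u_i^s\|^2$ and $\|\nabla u_i^s\|^2$ are differentiable at $s=0$.

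Let $\kappa:\R\to\R$ be smooth and odd, with $\kappa$ and $\kappa'$ bounded. In $\R^d$ consider
\[
v^t(x_1,\dots,x_d)=u^{t\kappa(x_3)}(x_1,x_2).
\]
Since $\kappa$ has Gaussian mean zero and $|\partial_3v^t|\leq Ct$, we have $\|v_i^t\|^2=w_i+o(t)$ and $E_i(t)=o(t)$. Also $\sum_i|\nabla v_i^t|^2=|\nabla(U+t\kappa f)|^2$. Finally, $\sum_i\lambda_i(v_i^t)^2=V(U+t\kappa f)^2$ outside a set of measure $O(t)$, on which both sides are $O(t^2)$. Expanding the squares, the terms of order $0$ and $1$ in $t$ integrate to zero, and
\[
\sum_iE_i(t)=t^2\Bigl(\|\kappa\|^2\int(|\nabla f|^2-Vf^2)\,d\gamma+\|\kappa'\|^2\|f\|^2\Bigr)+O(t^3).
\]
By Lemma \ref{l:compare}, the coefficient of $t^2$ is nonnegative. Now let $\kappa$ tend to the identity function in $W^{1,2}(\R,\gamma)$, so that $\|\kappa\|$ and $\|\kappa'\|$ tend to $1$.
\end{proof}

We need to test $Q$ with functions whose support is not compact. The function $F=(1+|x|)(|U|+|\nabla U|)$ is locally bounded in $\R^2$, and it belongs to $L^2(\gamma)$ by Lemma \ref{l:first}. Points have zero capacity in the plane, so we can fix $\eta_k\in C_c^\infty(X)$ with $0\leq\eta_k\leq1$, equal to $1$ on any given compact subset of $X$ for $k$ large, and such that $\|F\nabla\eta_k\|\to0$.

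\begin{lemma}\label{l:cutoff}
Let $h$ be odd and locally Lipschitz on $\wt X$, with $|h|\leq CF$. Suppose that $b\in L^1(\gamma)$ and $Q(h,\eta^2h)=\int\eta^2b\,d\gamma$ for all $\eta\in C_c^\infty(X)$. Then
\[
\int b\,d\gamma=\lim_kQ(\eta_kh,\eta_kh)\geq0 .
\]
If $\int b\,d\gamma=0$, then $(L+V-1)h=0$ weakly on $\wt X$.
\end{lemma}

\begin{proof}
The first claim follows from Lemma \ref{l:stable} and the identity
\[
Q(\eta_kh,\eta_kh)=Q(h,\eta_k^2h)+\|h\nabla\eta_k\|^2 .
\]
For the second, let $f$ be an odd test function. Since $Q$ is nonnegative, for large $k$ we have
\[
Q(h,f)^2=Q(\eta_kh,f)^2\leq Q(\eta_kh,\eta_kh)\,Q(f,f)\to0 .\qedhere
\]
\end{proof}

For a unit vector $e\in\R^2$, let $G_e\subset X$ be the open set over which $\partial_eU\neq0$.

\begin{lemma}\label{l:three}
The following hold.
\begin{itemize}
\item[(a)] $\|\nabla^2U\|^2=\sum_iw_i\lambda_i(\lambda_i-1)$.
\item[(b)] Each $G_e$ is connected or empty.
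\item[(c)] For every $c\in\R$ we have $\|\Delta U\|^2\leq\sum_iw_i(\lambda_i-c)^2$, with equality only if $\lambda_1=\lambda_2=\lambda_3=c$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By \eqref{e:derived}, Lemma \ref{l:cutoff} applies to $h=\partial_eU$ with $b=0$. Hence $\|\eta_k\nabla h\|^2\to\int(V-1)h^2\,d\gamma$. Fatou's lemma gives $\nabla h\in L^2(\gamma)$, and then the limit equals $\|\nabla h\|^2$. Sum over the two coordinate directions and use $\|\nabla u_i\|^2=w_i\lambda_i$.

(b) Let $G'$ be a component of $G_e$ and $h=\chi_{G'}\partial_eU$. This function is locally Lipschitz on $\wt X$, and
\[
Q(h,\eta^2h)=Q(\partial_eU,\eta^2h)=0 .
\]
By Lemma \ref{l:cutoff}, $(L+V-1)h=0$. Since $X$ is connected and $h\not\equiv0$, Theorem \ref{t:HW} shows that $h$ cannot vanish over a nonempty open set. So $G'=G_e$.

(c) Take $h=x\cdot\nabla U-cU$. By \eqref{e:U} and \eqref{e:derived},
\[
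h-\Delta U=(V-c)U,\qquad(L+V-1)h=2\Delta U-h .
\]
Thus Lemma \ref{l:cutoff} applies with
\[
b=h^2-2h\,\Delta U=(V-c)^2U^2-(\Delta U)^2,
\]
and the inequality follows. In the case of equality the same lemma gives $h=2\Delta U$, that is,
\[
\Delta U=(V-c)U\qquad\text{and}\qquad x\cdot\nabla U=(2V-c)U .
\]
By the second identity each $u_i$ is homogeneous. In the cone $\Omega_i$, the two sides of the first identity are then homogeneous of different degrees. So both vanish, and $\lambda_i=c$.
\end{proof}

\section{The Hessian estimate}

In view of Lemma \ref{l:three}, it remains to compare $\|\nabla^2U\|$ with $\|\Delta U\|$. Where $\nabla U\neq0$, let $\theta$ be the argument of $\nabla U$. On $X$ it is defined modulo $\pi$, so $\nabla\theta$ is well defined. We start with a topological fact.

\begin{lemma}\label{l:winding}
Let $\Gamma\subset X$ be a $C^1$ Jordan curve on which neither $\nabla U$ nor the tangential derivative of $\theta$ vanishes. Then the total variation of $\theta$ along $\Gamma$ equals $\pi$.
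\end{lemma}

\begin{proof}
For a loop $\sigma$ in $X$ put
\[
I(\sigma)=\wind(\sigma,p_1)-\wind(\sigma,p_2),
\]
where $p_1,p_2$ are the branch points. If there are fewer than two, the missing terms are omitted. Then $\sigma$ lifts to a closed loop in $\wt X$ if and only if $I(\sigma)$ is even. Also, $|I(\sigma)|\leq1$ when $\sigma$ is a Jordan curve.

A Jordan curve in $G_e$ lifts to a closed loop, namely on the sheet where $\partial_eU>0$. So $I$ vanishes on it. Every loop in the open set $G_e$ is homologous in $G_e$ to a sum of polygonal Jordan curves. Hence
\begin{equation}\label{e:exact}
I(\sigma)=0\qquad\text{for every loop $\sigma$ in }G_e .
\end{equation}

The total variation of $\theta$ along $\Gamma$ is $k\pi$ for some integer $k\geq1$. Parametrize $\Gamma$ by $\theta$. This gives a $k\pi$-periodic map $\tau\mapsto\Gamma(\tau)$, with a continuous lift along which $\nabla U$ is a positive multiple of $e(\tau)=(\cos\tau,\sin\tau)$. Both $\Gamma(\tau)$ and $\Gamma(\tau+\pi)$ belong to $G_{e(\tau)}$. By Lemma \ref{l:three}(b), we can close the arc $\Gamma|_{[\tau,\tau+\pi]}$ by a return path in $G_{e(\tau)}$. Call the resulting loop $\sigma_\tau$.

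Along the lift of $\sigma_\tau$, the function $\partial_{e(\tau)}U$ starts positive and ends negative. So the lift is not closed, and $I(\sigma_\tau)$ is odd. By \eqref{e:exact}, $I(\sigma_\tau)$ does not depend on the return path. For $\tau'$ close to $\tau$, the same path, extended by two short arcs of $\Gamma$, serves as a return path in $G_{e(\tau')}$. Hence $I(\sigma_\tau)$ is locally constant, and therefore constant.

Finally, the return paths of $\sigma_0,\sigma_\pi,\dots,\sigma_{(k-1)\pi}$ together form a loop in $G_{e(0)}$. By \eqref{e:exact},
\[
I(\Gamma)=\sum_{j=0}^{k-1}I(\sigma_{j\pi})=k\,I(\sigma_0).
\]
Since $|I(\Gamma)|\leq1$ and $I(\sigma_0)$ is odd, $k=1$.
\end{proof}

\begin{lemma}\label{l:hessian}
We have $\|\nabla^2U\|^2\leq\|\Delta U\|^2+\frac12\|\nabla U\|^2$.
\end{lemma}

\begin{proof}
Consider the vector field
\[
J=\partial_1U\,\nabla\partial_2U-\partial_2U\,\nabla\partial_1U .
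\]
It is single valued and continuous on $X$, and equals $|\nabla U|^2\nabla\theta$ where $\nabla U\neq0$. By \eqref{e:derived} and a direct computation,
\begin{equation}\label{e:J}
\dv(\rho J)=0,\qquad\partial_1J_2-\partial_2J_1=2\det\nabla^2U=(\Delta U)^2-|\nabla^2U|^2
\end{equation}
on $X$. By Lemma \ref{l:branch}, $J$ is locally bounded in $\R^2$, so \eqref{e:J} holds in the sense of distributions in the whole plane. By Lemmas \ref{l:first} and \ref{l:three}(a), $(1+|x|)|J|\in L^1(\gamma)$.

Consequently there is a locally Lipschitz function $S$ on $\R^2$ with
\[
\nabla S=\rho\,(J_2,-J_1),\qquad\int(1+|x|)|\nabla S|\,dx<\infty .
\]
By the Sobolev inequality we may choose the additive constant so that $S\in L^2(\R^2,dx)$. Along almost every ray from the origin $S$ has a limit, which must be $0$. Integrating along rays and using Fubini's theorem, we find that $S\in L^1(\R^2,dx)$ and $\int x\cdot\nabla S\,dx=-2\int S\,dx$. Together with \eqref{e:J} and $\nabla\rho=-x\rho$, this gives
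\begin{equation}\label{e:stream}
\|\nabla^2U\|^2-\|\Delta U\|^2=-\int\rho\,(x_1J_2-x_2J_1)\,dx=2\int S\,dx .
\end{equation}

The function $S$ is smooth in each $\Omega_i$ and is $C^1$ on $X$. Apply Sard's theorem in the phases, and its one-dimensional version on the $C^1$ curves which make up $N\setminus\Sigma$. It follows that almost every $s>0$ is a regular value of $S|_X$ and lies outside the countable set $S(\Sigma)$. By the coarea formula, we may also assume that $\{S=s\}$ has finite length. This level set is then a locally finite union of disjoint $C^1$ Jordan curves $\Gamma\subset X$.

We claim that their interiors cover $\{S>s\}$. Indeed, $\{S=s\}$ has finite length and $\{S>s\}$ has finite area, so there are arbitrarily large circles centered at $0$ on which $S<s$. Such a circle encloses finitely many of the curves. The part of the disc which is exterior to all of them is connected, so $S<s$ there, and the claim follows.

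On each curve $\Gamma$ we have $\nabla S\neq0$. Hence $\nabla U\neq0$, the vector $\nabla\theta$ is nonzero and tangent to $\Gamma$, and $|\nabla S|=\rho|\nabla U|^2|\nabla\theta|$. Lemma \ref{l:winding} gives $\int_\Gamma|\nabla\theta|\,d\HH^1=\pi$. If $A(\Gamma)$ denotes the enclosed area, the isoperimetric and Cauchy-Schwarz inequalities yield
\[
4\pi A(\Gamma)\leq\HH^1(\Gamma)^2\leq\pi\int_\Gamma\frac{d\HH^1}{|\nabla\theta|}
=\pi\int_\Gamma\frac{\rho|\nabla U|^2}{|\nabla S|}\,d\HH^1 .
\]
We sum over $\Gamma$, integrate in $s$, and use the coarea formula:
\[
4\int S\,dx\leq4\int_0^\infty|\{S>s\}|\,ds
\leq\int_0^\infty\!\!\int_{\{S=s\}}\frac{\rho|\nabla U|^2}{|\nabla S|}\,d\HH^1\,ds\leq\|\nabla U\|^2 .
\]
By \eqref{e:stream}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:main}]
The first assertion is contained in Lemmas \ref{l:plane} and \ref{l:measures}. Since $\Delta U=x\cdot\nabla U-VU$, the estimate \eqref{e:homog} is Lemma \ref{l:three}(c). As $\|\nabla U\|^2=\sum_iw_i\lambda_i$, Lemmas \ref{l:three} and \ref{l:hessian} give
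\[
\sum_iw_i\lambda_i\Bigl(\lambda_i-\frac32\Bigr)=\|\nabla^2U\|^2-\frac12\|\nabla U\|^2
\leq\|\Delta U\|^2\leq\sum_iw_i\Bigl(\lambda_i-\frac32\Bigr)^2 .
\]
The left side minus the right side equals $\frac32\bigl(\sum_iw_i\lambda_i-\frac32\bigr)$, which proves \eqref{e:star}. Equality in \eqref{e:star} forces equality in Lemma \ref{l:three}(c) with $c=3/2$.
\end{proof}

\section{The compactness lemma and the proof of Theorem \ref{t:gauss}}\label{s:compact}

The proof of part (a) below is the limiting argument of \cite{TV} and \cite{AMTV}, with the rescaled Green functions replaced by optimal triples.

\begin{lemma}\label{l:compact}
Let $u^k$ be optimal triples with weights $w^k\to w$, and suppose that $R(u^k)\to\lambda\in\R^3$.
\begin{itemize}
\item[(a)] All the $w_i$ are positive.
\item[(b)] If $\lambda_1=\lambda_2=\lambda_3$, then this common value is $3/2$ and $w=(\frac13,\frac13,\frac13)$. Moreover, after orthogonal changes of variables, a subsequence of $u^k$ converges in $L^2(\gamma)$ to a multiple of the $Y$-triple.
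\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{l:main}, we may regard all the $u^k$ as functions on $\R^2$. By Lemma \ref{l:exist}, along a subsequence $u_i^k/\|u_i^k\|\to v_i$, where $v$ is admissible and $\|v_i\|=1$. Then $u_i^k\to u_i:=\sqrt{w_i}\,v_i$, strongly in $L^2(\gamma)$ and weakly in $W^{1,2}(\gamma)$. The inequalities \eqref{e:S} pass to the limit, with $\mu_i=(L+\lambda_i)u_i$.

(a) Suppose for instance that $w_3=0$. Then $\mu_3=0$, so $\mu_1=\mu_2$. Hence $U=u_1-u_2$ solves $(L+V)U=0$ in $\R^2$ with $V$ bounded, and $\|U\|^2=w_1+w_2=1$. But $U$ vanishes a.e.\ on $\{v_3>0\}$, which has positive area. This contradicts Theorem \ref{t:HW}.

(b) Let $c\geq0$ be the common value. By \eqref{e:star}, $c\leq3/2$. By \eqref{e:homog}, $x\cdot\nabla u_i=cu_i$. So in polar coordinates $u_i=r^cf_i(\vartheta)$, where $f_i\in W^{1,2}(\Sph^1)$ is continuous and nonzero, and $\mu_i=\Delta u_i$. By \eqref{e:S}, $f_i''+c^2f_i=0$ on $\{f_i>0\}$. Thus $c>0$, and each component of $\{f_i>0\}$ is an arc of length $\pi/c\geq2\pi/3$.

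The three sets $\{f_i>0\}$ are disjoint. Hence $c=3/2$, each of these sets is a single arc, and on it $f_i=a_i\sin\frac32(\vartheta-\vartheta_i)$. On the ray which separates the phases $i$ and $j$ we have $\mu_i=\mu_j$, so $a_i=a_j$. Therefore $u$ is a multiple of the $Y$-triple, up to an orthogonal map, and the $w_i$ are equal.
\end{proof}

We first recover the bound for the maximum, which is the Gaussian form of the results of \cite{HHT2,ST}.

\begin{lemma}\label{l:max}
Every admissible triple $v$ satisfies $\max_iR(v_i)\geq3/2$.
\end{lemma}

\begin{proof}
For $k\geq1$, let $u^k$ be an optimal triple for $\Phi(\lambda)=\frac1k\log\sum_ie^{k\lambda_i}$, and put $\lambda^k=R(u^k)$. Then
\[
\max_i\lambda_i^k\leq\max_iR(v_i)+\frac{\log3}k,\qquad\frac{w_i^k}{w_j^k}=e^{k(\lambda_i^k-\lambda_j^k)} .
\]
Pass to a subsequence along which $\lambda^k$ and $w^k$ converge. By Lemma \ref{l:compact}(a), the ratios of the weights stay bounded, so $\lambda_i^k-\lambda_j^k\to0$. By Lemma \ref{l:compact}(b), $\lambda_i^k\to3/2$.
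\end{proof}

\begin{proof}[Proof of Theorem \ref{t:gauss}]
For $0<t\leq1/27$ put
\[
K_t=\Bigl\{w\in(0,1)^3:\ \sum_iw_i=1,\ \ w_1w_2w_3\geq t\Bigr\},\qquad
\Phi_t(\lambda)=\max_{w\in K_t}w\cdot\lambda .
\]
The function $\Phi_t(\lambda)$ is jointly continuous, strictly increasing in each $\lambda_i$, and nonincreasing in $t$, and $\Phi_{1/27}$ is the arithmetic mean.

For $t<1/27$, the convex set $K_t$ is bounded by a smooth curve of positive curvature, because $\sum_i\log w_i$ has negative definite Hessian. So $\Phi_t$ is smooth off the diagonal $\ell=\{\lambda_1=\lambda_2=\lambda_3\}$. For $\lambda\notin\ell$, its gradient is the point $w$ at which the maximum is attained, and thus
\begin{equation}\label{e:grad}
w_1w_2w_3=t,\qquad w\cdot\lambda=\Phi_t(\lambda).
\end{equation}

Let $M(t)$ be the minimum of $\Phi_t\circ R$ over admissible triples, which exists by Lemma \ref{l:exist}. Suppose, for a contradiction, that $M(1/27)<3/2$, and set
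\[
t_*=\inf\{t:\ M(t)<3/2\}.
\]
By continuity $t_*<1/27$. Choose $t_k\in(t_*,1/27)$ with $t_k\to t_*$, and minimizers $u^k$ for $\Phi_{t_k}$. Put $\lambda^k=R(u^k)$. Since $\Phi_{t_k}(\lambda^k)<3/2$, the $\lambda^k$ are bounded, and Lemma \ref{l:max} shows that $\lambda^k\notin\ell$. So we may normalize the $u^k$ to be optimal. Along a subsequence, $\lambda^k\to\lambda$ and $w^k\to w$, where $w_1w_2w_3=t_*$ by \eqref{e:grad}. Lemma \ref{l:compact}(a) gives $t_*>0$. Since $t_*<1/27$, Lemma \ref{l:compact}(b) gives $\lambda\notin\ell$.

We have $M(t_*)\geq3/2$, for otherwise $M(t)<3/2$ for some $t<t_*$. On the other hand, Lemma \ref{l:exist} provides an admissible triple $u$ with $R(u_i)\leq\lambda_i$. Hence
\[
\frac32\leq M(t_*)\leq\Phi_{t_*}(R(u))\leq\Phi_{t_*}(\lambda)\leq\frac32 .
\]
By strict monotonicity $R(u)=\lambda\notin\ell$. After normalization, $u$ is therefore optimal for $\Phi_{t_*}$, and by \eqref{e:grad} it satisfies \eqref{e:star} with equality. Lemma \ref{l:main} now forces $\lambda\in\ell$, a contradiction. So $M(1/27)\geq3/2$, which is the desired inequality.

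Suppose finally that $\sum_iR(u_i)=9/2$. After normalization, $u$ is optimal for the arithmetic mean and equality holds in \eqref{e:star}. So $R(u_i)=3/2$ for each $i$, and Lemma \ref{l:compact}(b), applied to the constant sequence, identifies $u$. Conversely, the members of the $Y$-triple have quotient $3/2$ by Lemma \ref{l:sphere}.
\end{proof}

By Lemma \ref{l:sphere}, Theorem \ref{t:main} is proved as well.

\section{The monotonicity formula for three phases}

We now derive Corollary \ref{c:acf} by the standard computation from \cite{ACF} and \cite[Chapter 12]{CS}.

\begin{proof}[Proof of Corollary \ref{c:acf}]
Take $\xi=0$, and write $B_r=B(0,r)$ and
\[
I_i(r)=\int_{B_r}|\nabla u_i|^2|y|^{1-n}\,dy .
\]

(a) A smooth nonnegative subharmonic function $v$ satisfies $2|\nabla v|^2\leq\Delta(v^2)$. Apply Green's formula to the mollifications of $u_i$ and pass to the limit. For a.e.\ $r$ this gives
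\begin{equation}\label{e:green}
I_i(r)\leq r^{1-n}\int_{\partial B_r}\Bigl(u_i\,\partial_ru_i+\frac{n-1}{2r}u_i^2\Bigr)d\HH^n .
\end{equation}
In particular, $I_i$ is finite and locally absolutely continuous.

It suffices to consider the range of $r$ where all the $I_i(r)$ are positive. For a.e.\ such $r$, the functions $u_i(r\,\cdot)$ are nonzero elements of $W^{1,2}(\Sph^n)$ whose pairwise products vanish. Write their Rayleigh quotients as $\alpha_i(\alpha_i+n-1)$. Then $\sum_i\alpha_i\geq9/2$ by Theorem \ref{t:gauss} and Lemma \ref{l:sphere}. From $(\partial_ru_i)^2+\alpha_i^2u_i^2/r^2\geq2\alpha_iu_i\partial_ru_i/r$ and \eqref{e:green} we get
\[
I_i'(r)=r^{1-n}\int_{\partial B_r}\Bigl((\partial_ru_i)^2+\frac{\alpha_i(\alpha_i+n-1)}{r^2}u_i^2\Bigr)d\HH^n\geq\frac{2\alpha_i}r\,I_i(r).
\]
Hence $(\log I_1I_2I_3)'\geq9/r$, as required.

(b) We may assume that $r<R/8$. Let $u_i$ be the Green function of the $i$-th domain, with the given pole and extended by zero. Away from the pole it agrees a.e.\ with a subharmonic function in $W^{1,2}_{loc}$ whose Laplacian is $\omega_i$. Testing against a cutoff function for $B_r\subset B_{2r}$, we obtain
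\[
\omega_i(B_r)\leq Cr^{n-1}I_i(2r)^{1/2}.
\]
Also $u_i\leq CR^{1-n}$ on $B_{3R/4}$. Averaging \eqref{e:green} over radii in $(R/4,R/2)$ and using Caccioppoli's inequality, we get $I_i(R/4)\leq CR^{2-2n}$. By part (a),
\[
\prod_{i=1}^3\omega_i(B_r)\leq Cr^{3n-3}\Bigl(\frac rR\Bigr)^{9/2}\prod_{i=1}^3I_i(R/4)^{1/2}\leq C\Bigl(\frac rR\Bigr)^{3n+3/2}.\qedhere
\]
\end{proof}

\end{document}
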